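\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newcommand\Zn{\mathbb{Z}}
\newcommand\Rn{\mathbb{R}}
\newcommand\Ex{\mathbb{E}}
\newcommand\Mass{\mathbf{M}}
\newcommand\bdy{\partial}
\newcommand\Phich{\Phi_{\mathrm{ch}}}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Euclidean Dehn functions and the connectivity of asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group of type $F_{n+1}$ whose $k$-dimensional Dehn function is $O(v^{(k+1)/k})$ for $1\le k\le n$. We prove that every asymptotic cone of $G$ is $n$-connected, and $\alpha$-H\"older $n$-connected for every $\alpha<1$. This extends Papasoglu's theorem to all dimensions; for example, the cones of $\mathrm{SL}_m(\Zn)$ are $(m-3)$-connected. Under the same hypothesis, every generalized Dehn function of dimension at most $n+1$ obeys the Euclidean bound, whatever the topology of the filling manifold. Both results hold for locally finite simplicial complexes of finite dimension. In that generality, ``H\"older'' cannot be improved to ``Lipschitz'' for any $n\ge2$.
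\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a finitely presented group, acting freely and cocompactly on a simply connected complex $X$. The Dehn function of $G$ measures the area needed to fill a loop of length $v$ in $X$ by a disk. An asymptotic cone of $G$ is a limit of rescaled copies of $X$. Gromov showed in \cite[5.F]{Gr93} that if all the cones are simply connected, then the Dehn function is polynomially bounded. The converse is false \cite{OS}, but Papasoglu proved in \cite{Pa} that a \emph{quadratic} bound does make every cone simply connected. Lytchak, Wenger, and Young strengthen his conclusion in \cite{LWY}: for each $\alpha<1$, every $\alpha$-H\"older loop in such a cone bounds an $\alpha$-H\"older disk.

Alonso, Wang, and Pride define in \cite{AWP} the higher Dehn functions $\delta^k$, which compare the volume of a $k$-sphere with that of a ball filling it. Riley extended Gromov's half of the picture to them in \cite{Ri}: if all cones of $G$ are $n$-connected, then $G$ is of type $F_{n+1}$ and $\delta^1,\dots,\delta^n$ are polynomially bounded. The natural extension of Papasoglu's half would say that the bounds
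\[
  \delta^k(v)\le Cv^{(k+1)/k},\qquad 1\le k\le n,
\]
which hold in Euclidean space, make every cone $n$-connected. As far as we know, this has not been proved for any $n\ge2$.

There are two obstacles. The first is that cutting a filling produces cycles of arbitrary topology, while the hypothesis concerns spheres. Gromov draws attention to the role of topological type in \cite[remark $6.34\frac12_+$(c)]{Gr99}. Following this remark, Groft attaches in \cite{G1} an isoperimetric profile to every compact manifold $M$ with boundary. He shows in \cite{G2} that for highly connected $X$ the profile does not depend on $M$ when $\dim M\ge4$. In dimension 3, however, filling arbitrary surfaces can be non-recursively harder than filling spheres \cite{Y11}.

The second obstacle is that one must approximate a filling at a large scale without losing control of its volume. The usual tool is the Deformation Theorem in the nerve of a cover, and its constants depend on the multiplicity of the cover. For this reason the closest earlier work, that of Basso, Wenger, and Young \cite{BWY}, assumes finite Nagata dimension. Under that assumption they show that Lipschitz $n$-connectedness implies Euclidean isoperimetric inequalities, and that these imply coning inequalities for currents.

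In this paper we overcome both obstacles. Theorem~\ref{T:type} says that if $\delta^1,\dots,\delta^n$ obey the Euclidean bounds, then so does the profile for every $M$ of dimension at most $n+1$, and so does the profile for chains. Our main result, theorem~\ref{T:cones}, says that every asymptotic cone is then $n$-connected, and $\alpha$-H\"older $n$-connected for every $\alpha<1$. Combined with the filling inequalities of Leuzinger and Young \cite{LY}, it shows that the cones of an irreducible nonuniform lattice of real rank $r\ge3$ are $(r-2)$-connected.

Neither theorem needs a group action or a bound on Nagata dimension, and in this generality the range $\alpha<1$ is sharp. Lipschitz $n$-connectedness always implies the Euclidean bounds (corollary~\ref{C:lip}), but theorem~\ref{T:example} shows that the converse fails for every $n\ge2$.

The main argument runs as follows. Take a $k$-sphere of size 1, sampled at spacing $1/M$, and fill it by a chain of least volume. Minimality lets us cover the chain by about $M^{k+1}$ balls of radius $1/M$. We round each vertex of the chain to the center of a ball by a random rule due to Miller, Peng, and Xu \cite{MPX}. The balls may overlap badly, but this costs only a factor $\log M$ in distance and a constant factor in the number of simplices. The Hurewicz theorem then splits the sphere into about $M^{k+1}$ spheres of size $(\log M)/M$, and we iterate, as \cite{Pa} and \cite{LWY} do for loops.

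Section~\ref{S:defs} contains the definitions, the rounding lemma, and growth estimates for minimal fillings. Independence of topological type is proved in section~\ref{S:type}. We split spheres in section~\ref{S:split} and deduce the main theorem in section~\ref{S:cones}. The counterexample is built in section~\ref{S:example}.

\section{Definitions and technical lemmas}\label{S:defs}

\subsection{Conventions}

Throughout, $X$ is a connected, locally finite simplicial complex of finite dimension. Its simplices are regular with unit edges, and it carries the length metric. On vertices we use the edge-path distance $d$, which is bi-Lipschitz to that metric. Simplicial chains are finite, oriented and integral, and $\|T\|$ is the sum of the absolute values of the coefficients of $T$. We write $\Mass$ for the mass of an integral current.

The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on dimensions, on H\"older exponents, and on the constants in the hypotheses.

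For a set $Z$, let $\Delta(Z)$ be the simplicial complex of all finite subsets of $Z$. A symbol $[z_0,\dots,z_j]$ with a repeated entry is the zero chain, so every map of sets induces a chain map. We regard $X$ as a subcomplex of $\Delta(X^{(0)})$. The diameter of a simplex of $\Delta(X^{(0)})$ is that of its vertex set.

\subsection{Profiles}

We use the profiles of \cite{G1}. For a cycle $z$, let $\FV(z)$ be the least norm of a chain with boundary $z$. The \emph{chain profile} $\Phich^{X,q}(v)$ is the supremum of $\FV(z)$ over the $(q-1)$-boundaries with $\|z\|\le v$.

Let $M$ be a compact connected orientable $q$-manifold with nonempty boundary. A map $(M,\bdy M)\to(X^{(q)},X^{(q-1)})$ is \emph{admissible} if the preimage of the open $q$-simplices is a disjoint union of open disks, each mapped homeomorphically onto one of them. Its volume is the number of these disks, and the same terms apply to maps $\bdy M\to X^{(q-1)}$. The \emph{profile for $M$}, written $\Phi^{X,M}(v)$, is the least number $A$ such that every admissible map on $\bdy M$ of volume at most $v$ which extends to $M$ has an admissible extension of volume at most $A$. If $G$ acts freely and cocompactly on $X$ and $X$ is $k$-connected, then $\Phi^{X,D^{k+1}}$ is the Dehn function $\delta^k$ of $G$, up to the usual equivalence.

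\begin{definition}
A profile $\Phi$ of dimension $q$ is \emph{Euclidean} if $\Phi(v)\le Cv^{q/(q-1)}$ for all $v\ge1$.
\end{definition}

We use the Deformation Theorem in the following form; see \cite[chapter 10]{ECH} and \cite[section 4]{G1}. If a simplicial cycle bounds an integral current of mass $m$, then it bounds a simplicial chain of norm at most $Cm$. The same holds for edge loops, Lipschitz disks and admissible disks. The proof works one simplex at a time, so $C$ depends only on $\dim X$.

\subsection{H\"older connectivity and cones}

Let $I=[0,1]$. For a map $f$ from a subset of $\Rn^q$ to a metric space, put $[f]_\alpha=\sup d(f(x),f(y))/|x-y|^\alpha$.

\begin{definition}
A metric space $Y$ is \emph{$\alpha$-H\"older $n$-connected} if there is a constant $C$ such that, for $0\le k\le n$, every $\alpha$-H\"older map $f\colon\bdy I^{k+1}\to Y$ has an extension $F\colon I^{k+1}\to Y$ with $[F]_\alpha\le C[f]_\alpha$. For $\alpha=1$ we say that $Y$ is \emph{Lipschitz $n$-connected}.
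\end{definition}

Standard simplices may be used here in place of cubes. The \emph{normalized} H\"older constant of a map on a cube or simplex is the constant obtained after identifying its domain affinely with the standard one.

An \emph{asymptotic cone} of $X$ is an ultralimit of the pointed graphs $(X^{(1)},d/\lambda_i,x_i)$, where $\lambda_i\to\infty$. It is a complete geodesic space.

\subsection{Random rounding}

The next lemma replaces the Deformation Theorem at large scales. The construction is that of \cite{MPX}, and an estimate of this kind for several clusters at once appears in \cite{MPVX}.

\begin{lemma}\label{L:round}
Let $Z$ be a finite nonempty set of vertices of $X$, and let $r\ge1$. There is a random map $\phi\colon X^{(0)}\to Z$ with the following properties.
\begin{enumerate}
\item $d(x,\phi(x))\le d(x,Z)+r\log(2|Z|)$ for all $x$.
\item For each $j$-simplex of $X$, the probability that $\phi$ is injective on its vertices is at most $2(2/r)^j$.
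\end{enumerate}
In particular, $\Ex\|\phi T\|\le Cr^{-j}\|T\|$ for every $j$-chain $T$ of $X$.
\end{lemma}

\begin{proof}
Let $E_z$, for $z\in Z$, be independent exponential variables of mean 1. Put $t_z(x)=d(x,z)/r-E_z$, and let $\phi(x)$ be the $z$ which minimizes $t_z(x)$. Almost surely there are no ties.

Suppose $\phi$ is injective on a simplex $\{x_0,\dots,x_j\}$. Each $t_z$ changes by at most $1/r$ along an edge. Hence $j+1$ of the numbers $t_z(x_0)$ lie within $2/r$ of the smallest one.

To bound the probability of this, fix a $j$-element set $S\subset Z$ and the values $E_z$ for $z\notin S$. Let $t$ be the least $t_z(x_0)$ with $z\notin S$. The set $S$ carries the $j$ smallest values exactly when $E_z>d(x_0,z)/r-t$ for every $z\in S$. Conditioned on this event, these $E_z$ are still independent. Since the exponential law has no memory, each inequality $t-t_z(x_0)\le2/r$ then has probability at most $2/r$. So $\phi$ is injective on the simplex with probability at most $(2/r)^j$.

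Finally, condition on the event $\max_zE_z\le\log(2|Z|)$, which has probability at least $1/2$. This gives (2). Comparing $\phi(x)$ with a point of $Z$ nearest to $x$ gives (1).
\end{proof}

\subsection{Growth of minimal fillings}

The estimates in this subsection are of a standard type; compare \cite{Gr83,Pa,We}. Let $T$ be a $j$-chain with $j\ge2$, and let $x$ be one of its vertices. For an integer $s\ge0$, let $T_s$ be the part of $T$ carried by the simplices with a vertex within distance $s$ of $x$. Put $f(s)=\|T_s\|$.

\begin{lemma}\label{L:growth}
\begin{enumerate}
\item If $\bdy T$ has no vertex within distance $s+1$ of $x$, then $\|\bdy T_s\|\le(j+1)(f(s+1)-f(s))$.
\item If $f(s)\le C(f(s+1)-f(s))^{j/(j-1)}$ for $0\le s<R$, then $f(s)\ge c(s+1)^j$ for $0\le s\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
All vertices of $\bdy T_s$ lie within distance $s+1$ of $x$. On the faces with this property, $\bdy T_s$ agrees with $-\bdy(T-T_s)$, and hence with $-\bdy(T_{s+1}-T_s)$. This proves (1). In (2) we have $f(s)\ge1$ and $f(s+1)\ge f(s)(1+cf(s)^{-1/j})$. So $f^{1/j}$ increases by a definite amount at each step.
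\end{proof}

\begin{lemma}\label{L:minimal}
Suppose $\Phich^{X,j}$ is Euclidean, and let $T$ be a $j$-chain with $\|T\|=\FV(\bdy T)$.
\begin{enumerate}
\item Every vertex of $T$ lies within $C\|T\|^{1/j}$ of a vertex of $\bdy T$.
\item Let $r\ge1$. A set of vertices of $T$, at distance at least $r$ from each other and from the vertices of $\bdy T$, has at most $C\|T\|/r^j$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $T_s$ is a minimal filling of its own boundary, so $f(s)\le C\|\bdy T_s\|^{j/(j-1)}$. By lemma~\ref{L:growth}, $f(s)\ge c(s+1)^j$ as long as $s+1$ is at most the distance from $x$ to the vertices of $\bdy T$. This gives (1). Statement (2) is trivial for $r<2$. Otherwise take $s=\lfloor r/2\rfloor-1$; the chains $T_s$ around the given vertices have no simplex in common.
\end{proof}

We also need the version for disks. The least area of a null-homotopic edge loop $\gamma$ is realized by a simplicial map $g\colon D\to X$ from a triangulated disk whose boundary runs along $\gamma$, with pauses allowed. The area counts the \emph{essential} triangles, those on which $g$ is injective.

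\begin{lemma}\label{L:disk}
Suppose $\Phi^{X,D^2}$ is Euclidean, and let $g$ be a least-area filling of $\gamma$. Then lemma~\ref{L:minimal} holds with $j=2$ for the vertices of the images of the essential triangles, with the area of $g$ in place of $\|T\|$ and $\gamma$ in place of $\bdy T$.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of an essential triangle, and let $x=g(v)$. Extend the function $w\mapsto d(x,g(w))$ linearly over $D$. For integers $0\le s<d(x,\gamma)$, let $c_s$ be the outer boundary curve of the component of $v$ in the set where this function is less than $s+\frac12$. The curves $c_s$ bound nested disks $D_s$. Let $\ell_s$ be the number of essential triangles crossed by $c_s$, and let $a_s\ge1$ be the number which meet $D_s$. No triangle is crossed by two of the curves, and $a_s\ge a_{s-1}+\ell_s$.

The edge loop along the inner side of $c_s$ maps to a loop of length at most $\ell_s$. By minimality, $a_s-\ell_s\le C\ell_s^2$. Thus $\ell_s\ge c\sqrt{a_s}$. As in lemma~\ref{L:growth}, this gives $a_s\ge c(s+1)^2$, and so $\ell_s\ge c(s+1)$. Summing, at least $c(s+1)^2$ essential triangles map into the ball of radius $s+1$ about $x$. Both statements follow as before.
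\end{proof}

\section{Euclidean profiles and topological type}\label{S:type}

\begin{theorem}\label{T:type}
Let $n\ge1$ and let $X$ be $n$-connected. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Phi^{X,D^q}$ is Euclidean for $2\le q\le n+1$.
\item[(b)] $\Phi^{X,D^2}$ is Euclidean, and $\Phich^{X,q}$ is Euclidean for $2\le q\le n+1$.
\item[(c)] $\Phi^{X,M}$ is Euclidean for every $M$ with $2\le\dim M\le n+1$.
\end{enumerate}
\end{theorem}

When these conditions hold, we say that $X$ is \emph{Euclidean up to dimension $n+1$}. The same proof gives the following, which is known from \cite{BWY} when $X$ has finite Nagata dimension.

\begin{corollary}\label{C:lip}
If $X$ is Lipschitz $n$-connected, then it is Euclidean up to dimension $n+1$.
\end{corollary}

Both statements come from the next lemma, which says that it is enough to fill boundaries of simplices. Its proof combines a sum over scales, as in \cite{Y13}, with the cutting argument of \cite{Gr83,We}.

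\begin{lemma}\label{L:simplices}
Let $\iota$ be a chain map from the $(n+1)$-skeleton of $\Delta(X^{(0)})$ to the integral currents of $X$. Suppose that $\iota\sigma=\sigma$ for simplices of $X$, and that $\Mass(\iota\sigma)\le C(\diam\sigma)^j$ for every $j$-simplex $\sigma$ with $j\ge1$. Then $\Phich^{X,q}$ is Euclidean for $2\le q\le n+1$.
\end{lemma}

\begin{proof}
Let $z\ne0$ be a $j$-cycle with $1\le j\le n$. Put $V=\|z\|$ and $p=(j+1)/j$. Call $z$ \emph{thick} if its vertex set has diameter at most $CV^{1/j}$ and, for each $r\ge1$, lies within distance $r$ of at most $C(1+V/r^j)$ of its points.

We first show that $\FV(z)\le CV^p$ when $z$ is thick. Let $a$ be the least integer with $2^a\ge V^{1/j}$. For $1\le i\le a$, choose a set $Z_i$ of at most $C2^{(a-i)j}$ vertices which is $2^i$-dense in the vertex set of $z$. Let $\phi_i$ be given by lemma~\ref{L:round} for $Z_i$ and $r=2^i$, independently for different $i$. Let $\phi_0$ be the identity, and let $\phi_{a+1}$ be the constant map to a vertex of $z$.

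Order the vertices of $X$. For $0\le i\le a$, define the prism operator
\[
  h_i[x_0,\dots,x_j]=\sum_{l=0}^j(-1)^l[\phi_ix_0,\dots,\phi_ix_l,\phi_{i+1}x_l,\dots,\phi_{i+1}x_j].
\]
Then $\bdy h_iz=\phi_{i+1}z-\phi_iz$, so $-\iota\sum_ih_iz$ has boundary $z$. On a simplex of $z$, each term of $h_i$ has diameter at most $C2^i(a-i+1)$. The $l$th term vanishes unless $\phi_i$ is injective on an $l$-simplex and $\phi_{i+1}$ is injective on a $(j-l)$-simplex. By independence, this has probability at most $C2^{-ij}$. Therefore
\[
  \Ex\,\Mass\Bigl(\iota\sum_ih_iz\Bigr)\le C\sum_{i=0}^aV2^{-ij}\bigl(2^i(a-i+1)\bigr)^{j+1}\le CV2^a\le CV^p.
\]
The Deformation Theorem gives $\FV(z)\le CV^p$.

For general $z$ we use induction on $j$. A 1-cycle is a sum of simple loops whose lengths add up to $V$, and these are thick. This settles $j=1$.

Let $j\ge2$, and use a second induction on $V$. Choose $\epsilon>0$ so that $(1+\epsilon)^p2^{1-p}\le1-\epsilon$. For a vertex $x$ of $z$, define $z_s$ and $f(s)$ as in lemma~\ref{L:growth}. By that lemma and the case $j-1$, the cycle $\bdy z_s$ has a filling $e_s$ with
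\[
  \|e_s\|\le C\bigl(f(s+1)-f(s)\bigr)^{j/(j-1)}.
\]

Suppose that for some $x$ and $s$ we have $t:=f(s)/V\le\frac12$ and $\|e_s\|\le\epsilon f(s)$. Then $z$ is the sum of the cycles $z_s-e_s$ and $z-z_s+e_s$. Their norms are at most $(1+\epsilon)tV$ and $(1-(1-\epsilon)t)V$, both less than $V$. By the choice of $\epsilon$,
\[
  \bigl((1+\epsilon)t\bigr)^p+\bigl(1-(1-\epsilon)t\bigr)^p\le(1-\epsilon)t+1-(1-\epsilon)t=1.
\]
So the bound for $z$ follows from the bounds for the two summands, with the same constant.

Otherwise lemma~\ref{L:growth} shows that, for every $x$, we have $f(s)\ge c(s+1)^j$ up to and including the first $s$ with $f(s)>V/2$. That value of $s$ is at most $CV^{1/j}$. Two parts of $z$ of norm greater than $V/2$ share a simplex, which bounds the diameter of $z$. The lower bound on $f$ also shows that an $r$-separated set of vertices of $z$ has at most $C(1+V/r^j)$ elements. Thus $z$ is thick.
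\end{proof}

\begin{proof}[Proof of theorem~\ref{T:type}]
Assume (a). We map the $(n+1)$-skeleton of $\Delta(X^{(0)})$ to $X$ by induction on dimension, using the identity on simplices of $X$. Edges go to shortest edge paths. If $\sigma$ is a $j$-simplex with $j\ge2$, then $\bdy\sigma$ is already mapped admissibly, with volume at most $C(\diam\sigma)^{j-1}$. By (a), this map extends over $\sigma$ with volume at most $C(\diam\sigma)^j$. The induced chain map satisfies lemma~\ref{L:simplices}, so (b) holds.

Assume (b). By \cite[theorem 1]{G2}, if $q=\dim M\ge3$ and $X$ is $(q-1)$-connected, then $\Phi^{X,M}\le\Phich^{X,q}$. If $q=2$, collapse $M$ onto a union of disks, one for each boundary circle, joined by a tree. Fill each circle separately and map the tree into $X^{(1)}$. Since $v^2$ is superadditive, (c) follows. Clearly (c) implies (a).
\end{proof}

\begin{proof}[Proof of corollary~\ref{C:lip}]
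Build a map as in the preceding proof, now with Lipschitz constant at most $C\diam\sigma$ on each simplex $\sigma$. Lemma~\ref{L:simplices} applies to the resulting currents. A loop of length $v$ bounds a Lipschitz disk of area at most $Cv^2$, so (b) holds.
\end{proof}

\section{Splitting spheres}\label{S:split}

We now state the finite, combinatorial property which will pass to the cones.

\begin{definition}
A metric space $Y$ \emph{splits $k$-spheres} at scale $r$, with constant $C$, if the following holds. Let $\tau$ be a triangulation of $S^k$ with $N$ top simplices. Let $p\colon\tau^{(0)}\to Y$ send adjacent vertices to points at distance at most $r$. Then there are a finite set $Z\supseteq\tau^{(0)}$, an extension $p\colon Z\to Y$, and oriented $(k+1)$-simplices $\sigma_1,\dots,\sigma_m$ of $\Delta(Z)$, not necessarily distinct, such that:
\begin{enumerate}
\item $|Z|,\,m\le CN^{(k+1)/k}$ and $\diam p(Z)\le CNr$;
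\item $\diam p(\sigma_i)\le Cr\log N$ for all $i$;
\item in the $k$-skeleton of $\Delta(Z)$, the sphere $\tau$ is homotopic to the sum of the spheres $\bdy\sigma_i$ (for $k=1$, to a product of conjugates of them).
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:split}
Let $X$ be $n$-connected and Euclidean up to dimension $n+1$, and let $1\le k\le n$. Then $X^{(0)}$ splits $k$-spheres at every scale $r\ge1$, with a constant independent of $r$.
\end{lemma}

\begin{proof}
Put $q=k+1$, and first let $k\ge2$. Define a chain map $\iota\colon C_*(\tau)\to C_*(X)$ as follows. It is $p$ on vertices, it sends edges to shortest paths, and it sends each higher simplex $\sigma$ to a minimal filling of $\iota\bdy\sigma$. By induction on $j$, using theorem~\ref{T:type}(b) and lemma~\ref{L:minimal}(1), each $j$-simplex $\sigma$ has $\|\iota\sigma\|\le Cr^j$, and $\iota\sigma$ lies within $Cr$ of $p(\sigma)$.

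Let $T$ be a minimal filling of $\iota[\tau]$. Then $\|T\|\le CN^{q/k}r^q$. Among the vertices of $T$ at distance at least $r$ from those of $\bdy T$, choose a maximal $r$-separated set. Let $Z'$ be its union with $p(\tau^{(0)})$. By lemma~\ref{L:minimal},
\[
  |Z'|\le CN^{q/k}\qquad\text{and}\qquad\diam Z'\le CNr.
\]
Every vertex of $T$, and every vertex of each $\iota\sigma$, is within $Cr$ of $Z'$. Let $\phi$ be given by lemma~\ref{L:round} for $Z'$ and $r$. It moves these vertices by at most $Cr\log N$. Let $Z$ be the disjoint union of $\tau^{(0)}$ and $Z'$, and extend $p$ by the inclusion of $Z'$.

For each simplex $\sigma$ of $\tau$ choose a vertex $v_\sigma$ of $\sigma$. Define chains in $\Delta(Z)$ by induction on dimension:
\[
  h\sigma=v_\sigma*(\sigma-\phi\iota\sigma-h\bdy\sigma).
\]
Here $*$ denotes the cone, and $h\bdy\sigma=0$ if $\sigma$ is a vertex. The chain in parentheses is a reduced cycle, so $\bdy h+h\bdy=1-\phi\iota$. The vertices of $h\sigma$ map within $Cr\log N$ of $p(\sigma)$. Also $\Ex\|\phi\iota\sigma\|\le C$, and hence $\Ex\|h\sigma\|\le C$.

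The chain $b=\phi T+h[\tau]$ now satisfies $\bdy b=[\tau]$ and $\Ex\|b\|\le CN^{q/k}$. Choose $\phi$ so that $\|b\|\le CN^{q/k}$, and write $b=\sigma_1+\dots+\sigma_m$ with $m=\|b\|$. Conditions (1) and (2) hold. The $k$-skeleton of $\Delta(Z)$ is $(k-1)$-connected, so (3) follows from the Hurewicz theorem.

Now let $k=1$. For each edge $e=[v,w]$ of $\tau$, choose a shortest path $\gamma_e$ from $p(v)$ to $p(w)$. These paths form a loop $\gamma$ of length at most $Nr$. Let $g$ be a least-area filling of $\gamma$. Define $Z'$, $Z$ and $\phi$ as before, using lemma~\ref{L:disk} in place of lemma~\ref{L:minimal}. The simplicial map $\phi\comp g$ expresses $\phi\gamma$ as a product of conjugates of boundaries of triangles. These triangles have diameter at most $Cr\log N$, and their expected number is at most $CN^2$.

It remains to compare $\tau$ with $\phi\gamma$. For each $e$, consider the loop formed by $e$, the path $\phi\gamma_e$, and the edges $[v,\phi p(v)]$ and $[w,\phi p(w)]$. After collapsed edges are deleted, its expected length is at most $C$. Cone it to $v$. In total this adds an expected number $CN$ or fewer of triangles, each of diameter at most $Cr\log N$. A suitable choice of $\phi$ finishes the proof.
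\end{proof}

\begin{lemma}\label{L:splitCone}
Under the same hypotheses, every asymptotic cone $Y$ of $X$ splits $k$-spheres at every scale $r>0$, with a constant independent of $r$.
\end{lemma}

\begin{proof}
Represent $p\colon\tau^{(0)}\to Y$ by maps $p_i\colon\tau^{(0)}\to X^{(0)}$. For almost all $i$ with respect to the ultrafilter, lemma~\ref{L:split} applies to $p_i$ at scale $2r\lambda_i$. There are only finitely many possibilities for the data $(Z,\sigma_1,\dots,\sigma_m)$ up to isomorphism fixing $\tau$, so one of them occurs for almost all $i$. By condition (1), the extended maps $p_i\colon Z\to X^{(0)}$ have an ultralimit $Z\to Y$. It has the required properties.
\end{proof}

\section{Asymptotic cones}\label{S:cones}

\begin{theorem}\label{T:cones}
Let $X$ be $n$-connected and Euclidean up to dimension $n+1$. Then every asymptotic cone of $X$ is $n$-connected, and is $\alpha$-H\"older $n$-connected for every $0<\alpha<1$.
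\end{theorem}

A group of type $F_{n+1}$ acts freely and cocompactly on some $n$-connected $X$, and its cones are bi-Lipschitz to cones of $X$. So we have the higher-dimensional form of Papasoglu's theorem.

\begin{corollary}\label{C:groups}
Let $G$ be a group of type $F_{n+1}$ with $\delta^k(v)=O(v^{(k+1)/k})$ for $1\le k\le n$. Then all asymptotic cones of $G$ are $n$-connected, and $\alpha$-H\"older $n$-connected for every $0<\alpha<1$.
\end{corollary}

Let $\Gamma$ be an irreducible nonuniform lattice in a connected, center-free semisimple Lie group without compact factors, of real rank $r\ge3$. Leuzinger and Young prove in \cite{LY} that the Dehn function of $\Gamma$ is quadratic, and that its chain profile of dimension $q$ grows like $v^{q/(q-1)}$ for $2\le q<r$. This is condition (b) of theorem~\ref{T:type} with $n=r-2$.

\begin{corollary}
All asymptotic cones of $\Gamma$ are $(r-2)$-connected. In particular, those of $\mathrm{SL}_m(\Zn)$ are $(m-3)$-connected for $m\ge4$.
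\end{corollary}

By lemma~\ref{L:splitCone} and induction on $k$, theorem~\ref{T:cones} follows from the next two lemmas. In both of them we assume that $Y$ is a complete geodesic space which splits $k$-spheres at all scales with a single constant, and that $Y$ is $\beta$-H\"older $(k-1)$-connected for every $\beta<1$. The last condition is automatic for $k=1$. Put $q=k+1$.

\begin{lemma}\label{L:loss}
Let $0<\alpha<\beta<1$. Every $\beta$-H\"older map $f\colon\bdy I^q\to Y$ has an extension $F\colon I^q\to Y$ with $[F]_\alpha\le C[f]_\beta$.
\end{lemma}

\begin{proof}
Put $H=[f]_\beta$; we may assume $H>0$. Let $M$ be a large integer. Until $M$ is fixed, constants written $C$ or $c$ do not depend on it.

Let $\tau$ be the standard triangulation of the grid of mesh $1/M$ on $\bdy I^q$. It has at most $CM^k$ top simplices. Split the restriction of $f$ to $\tau^{(0)}$ at scale $r=CHM^{-\beta}$. We obtain $Z$, $p$ and $\sigma_1,\dots,\sigma_m$, with $|Z|,\,m\le CM^q$.

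Let $K$ be the $k$-skeleton of $\Delta(Z)$; it contains $\tau$. Using $\beta$-H\"older $(k-1)$-connectedness one dimension at a time, extend $f$ and $p$ to a map $\psi\colon K\to Y$. We can do this so that the normalized $\beta$-H\"older constant on each simplex $\sigma$ is at most $C(r+\diam p(\sigma))$. In particular, the normalized constant on $\bdy\sigma_i$ is at most $CHM^{-\beta}\log M$.

Since $m\le CM^q$, we can place cubes $Q_1,\dots,Q_m$ of side $\rho=c/M$ in $I^q$, at distance at least $\rho$ from each other and from $\bdy I^q$. Let $A$ be $I^q$ with their interiors removed. By condition (3) of the splitting, there is a map $g\colon A\to K$ which is the inclusion of $\tau$ on $\bdy I^q$ and a standard piecewise linear parametrization of $\bdy\sigma_i$ on $\bdy Q_i$. We may take $g$ piecewise linear. For given $M$ only finitely many combinatorial situations occur, so the Lipschitz constant of $g$ is bounded in terms of $M$.

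Now fix $M$ so large that $CM^{-\beta}\log M\le\rho^\alpha$. We have extended $f$ to the map $\psi\comp g$ on $A$. This map has $\beta$-H\"older constant at most $\Lambda H$, where $\Lambda$ is independent of $f$. Its normalized $\beta$-H\"older constant on each $\bdy Q_i$ is at most $\rho^\alpha H$.

Repeat the construction inside each $Q_i$, and so on, and call the resulting map $F$. A cube $Q$ of generation $l$ has side $\rho^l$, and the normalized constant on $\bdy Q$ is at most $\rho^{\alpha l}H$. Let $A_Q$ be $Q$ with the interiors of the next generation removed. Then
\begin{equation}\label{E:local}
  d(F(x),F(y))\le\Lambda H\rho^{\alpha l}\bigl(|x-y|/\rho^l\bigr)^\beta\le C\Lambda H|x-y|^\alpha\qquad(x,y\in A_Q).
\end{equation}
Summing a geometric series, we see that the image of $Q$ has diameter at most $C\Lambda H\rho^{\alpha l}$, where $C$ may now depend on $\rho$. Since $Y$ is complete, $F$ extends continuously to all of $I^q$.

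If $x\in Q$ and $x'\in\bdy Q$, then either $x\in A_Q$ or $|x-x'|\ge\rho^{l+1}$. In both cases $d(F(x),F(x'))\le C\Lambda H|x-x'|^\alpha$. For arbitrary $x\ne y$, let $Q$ be the last cube which contains both. If $x$ lies in a cube of the next generation, let $x'$ be the point where the segment from $x$ to $y$ leaves that cube; otherwise let $x'=x$. Define $y'$ in the same way. Then $x',y'\in A_Q$. The preceding estimate and \eqref{E:local} give $[F]_\alpha\le C\Lambda H$.
\end{proof}

The loss of exponent is removed by a Whitney extension.

\begin{lemma}
$Y$ is $\alpha$-H\"older $k$-connected for every $0<\alpha<1$, and every continuous map $\bdy I^q\to Y$ extends continuously to $I^q$.
\end{lemma}

\begin{proof}
Choose $\beta$ with $\alpha<\beta<1$. Take a Whitney triangulation of the open cube. Its simplices have finitely many shapes up to scaling, and their diameters are comparable to their distances from $\bdy I^q$. Given $f\colon\bdy I^q\to Y$, let $F(v)=f(\bar v)$ for each vertex $v$, where $\bar v$ is a nearest boundary point.

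Extend $F$ over the $k$-skeleton by $\beta$-H\"older $(k-1)$-connectedness, and then over the $q$-simplices by lemma~\ref{L:loss}. On each $q$-simplex $\sigma$, the normalized $\alpha$-H\"older constant of $F$ is at most $C\diam F(\sigma^{(0)})$. If $f$ is continuous, it is uniformly continuous, and so $F$ is a continuous extension of $f$.

If $[f]_\alpha=H$, then $\diam F(\sigma^{(0)})\le CH(\diam\sigma)^\alpha$. Hence $[F|_\sigma]_\alpha\le CH$, and
\[
  d(F(x),f(\bar x))\le CH\dist(x,\bdy I^q)^\alpha.
\]
When $|x-y|\ge\frac12\dist(x,\bdy I^q)$, compare $x$ and $y$ through $\bar x$ and $\bar y$. Otherwise the segment from $x$ to $y$ meets a bounded number of simplices. In both cases $d(F(x),F(y))\le CH|x-y|^\alpha$.
\end{proof}

\section{Failure of Lipschitz connectivity}\label{S:example}

\begin{theorem}\label{T:example}
For every $k\ge2$ there is a $k$-connected simplicial complex $X$, of dimension $k+1$ and bounded degree, which is Euclidean up to dimension $k+1$ but is not Lipschitz $k$-connected. Moreover, $X$ has an asymptotic cone which is not Lipschitz $k$-connected.
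\end{theorem}

We exploit the fact, which goes back to L.~C. Young \cite{LCY}, that twice a cycle may be cheaper to fill than the cycle itself. A chain can cover a region twice and use this saving on every small cube of the region. A Lipschitz map is nearly affine at most points and small scales, so it must treat its two sheets separately.

\subsection{The construction}

Put $q=k+1$. Let $\Sigma$ and $\Sigma'$ be copies of the Freudenthal triangulation of $\bdy I^q$. Take the double mapping cylinder of simplicial maps from a triangulated $k$-sphere, of degree 1 to $\Sigma$ and of degree 2 to $\Sigma'$. Attach to $\Sigma'$ the mapping cone of a simplicial map of degree 4. The result is a finite $(k-1)$-connected complex $W^\circ$ with
\[
  H_k(W^\circ)=\Zn/4,\qquad[\Sigma']=1,\qquad[\Sigma]=2.
\]
Attach a solid cube $P$ along $\Sigma'$ to obtain a $k$-connected complex $W$. We record the key property:
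\begin{equation}\label{E:mod4}
\begin{minipage}{0.85\textwidth}
$W$ has a $q$-chain with boundary $a\Sigma$ and multiplicity $b$ on $P$ if and only if $b\equiv2a\pmod4$.
\end{minipage}
\end{equation}

Embed $W$ linearly in $I^q\times\Rn^N$, so that $\Sigma=\bdy I^q\times\{0\}$ and $P$ is a unit cube in $\{0\}\times\Rn^N$. For this it suffices to place $P$ and each remaining vertex in independent directions. Give $W$ the length metric. The projection $\pi\colon W\to I^q$ is 1-Lipschitz, is the identity on $\Sigma$, and is constant on $P$.

Given integers $m_1,m_2,\ldots\ge2$, define length spaces $Z_i$ with \emph{marked} cubes. Let $Z_1=W$, with $P$ marked. To form $Z_{i+1}$, divide each marked cube of $Z_i$ into $m_i^q$ equal \emph{small cubes}. Remove the interior of each small cube $Q$, and glue in a copy $W_Q$ of $W$, scaled so that its copy of $\Sigma$ is $\bdy Q$. The marked cubes of $Z_{i+1}$ are the new copies of $P$. The maps $\pi$ combine to give a 1-Lipschitz map $Z_{i+1}\to Z_i$, which we also call $\pi$.

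\subsection{Volume bounds}

\begin{lemma}\label{L:upper}
There is a constant $C$, independent of $i$ and of the numbers $m_1,m_2,\dots$, with the following property. For $1\le j\le k$, every polyhedral $j$-cycle $z$ in $Z_i$ bounds an integral current of mass at most $C\Mass(z)^{(j+1)/j}$. Every polygonal loop of length $\ell$ bounds a Lipschitz disk of area at most $C\ell^2$.
\end{lemma}

\begin{proof}
We use the averaging step of the Deformation Theorem: a Lipschitz chain or map of dimension less than $q$ in a $q$-cube can be projected radially to the boundary, from a suitable center, with its volume multiplied by at most $C$.

A \emph{piece} of $Z_i$ is one of the scaled copies of $W$, with the interiors of its small cubes removed if it has any. The pieces form a rooted tree. Each piece $B$ other than the root is attached to its parent along its copy $\Sigma_B$ of $\Sigma$.

First, if $B$ has scale $s$, then $\Sigma_B$ bounds a chain of mass at most $Cs^q$. By \eqref{E:mod4}, it bounds twice the copy of $P$ plus a fixed chain in the copy of $W^\circ$. If the copy of $P$ has been removed, write it as the sum of its small cubes $Q$. By \eqref{E:mod4} with $(a,b)=(2,0)$, each $2\bdy Q$ bounds a chain of mass at most $C\operatorname{vol}Q$ in the part $W^\circ$ of $W_Q$. This proves the claim.

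Next suppose that $z$ lies in a single piece. The finite $k$-connected complex $W$ satisfies the stated inequalities, and they are invariant under scaling. So we can fill $z$ efficiently in the full copy of $W$. If $j<k$, project the filling out of the small cubes. The same works for disks, since $q>2$. If $j=k$, the filling has constant multiplicity on each small cube $Q$. Replace $Q$ by the filling of $\bdy Q$ just constructed.

Finally we reduce to a single piece. For $B$ not the root, let $U_B$ be the union of $B$ and its descendants, with $\Sigma_B$ removed. Let $z^B$ be the part of $z$ in $U_B$; its boundary lies in $\Sigma_B$. Map $z^B$ by $\pi$ to the solid cube bounded by $\Sigma_B$. This collapses all the descendants of $B$ to a point. Then project radially. We obtain a chain $c_B$ in $\Sigma_B$ with $\bdy c_B=\bdy z^B$, whose mass is at most $C$ times the mass of $z$ in $B\setminus\Sigma_B$. For the root, put $z^B=z$ and $c_B=0$. The chains
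\[
  z_B=(z^B-c_B)-\sum_{B'\text{ child of }B}(z^{B'}-c_{B'})
\]
are cycles, each in its own piece. They add up to $z$, and their total mass is at most $C\Mass(z)$. Since $v^{(j+1)/j}$ is superadditive, this proves the statement for cycles.

For a loop, apply the same two projections to each of its arcs in $U_B$. This gives arcs in $\Sigma_B$ with the same endpoints. They form a system of non-crossing chords, which divides the loop into loops lying in single pieces, of total length at most $C\ell$. Fill these separately.
\end{proof}

\subsection{Lipschitz bounds}

\begin{lemma}\label{L:lower}
For every $L\ge1$ there are $i$ and $m_1,\dots,m_{i-1}$ such that the identity map $\bdy I^q\to\Sigma\subset Z_i$ has no $L$-Lipschitz extension $I^q\to Z_i$.
\end{lemma}

\begin{proof}
For an extension $u$, let $A(u)$ be the integral of $|Ju|$ over the preimage of the marked cubes. Let $a_i$ be the infimum of $A(u)$ over the $L$-Lipschitz extensions into $Z_i$. If there is such an extension, then $a_i\le L^q$. By \eqref{E:mod4}, $a_1\ge2$. It therefore suffices to show that, if $a_i$ is finite, then $a_{i+1}\ge2a_i-1$ for some choice of $m_i$.

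Suppose not. Then for every choice $m_i=m$ there is an $L$-Lipschitz extension $u_m$ into $Z_{i+1}$ with $A(u_m)<2a_i-1$. Along a subsequence, the maps $\pi\comp u_m\colon I^q\to Z_i$ converge uniformly to an $L$-Lipschitz extension $v$. We will show that $\liminf A(u_m)\ge2A(v)$. Since $A(v)\ge a_i$, this is a contradiction.

Let $\epsilon>0$. Consider a point of differentiability of $v$ which maps into the interior of a marked cube, and at which $Jv\ne0$. For a small ball $D$ about this point, $v|_D$ has degree $\pm1$ over a closed ellipsoid $E$ disjoint from $v(\bdy D)$. At almost every such point, the ratio of $\operatorname{vol}E$ to $\int_D|Jv|$ can be made arbitrarily close to 1. By Rademacher's theorem and the Vitali covering theorem, there are finitely many disjoint such balls $D_l$ whose ellipsoids satisfy
\[
  \sum_l\operatorname{vol}E_l\ge A(v)-\epsilon.
\]
For large $m$, the map $\pi\comp u_m|_{D_l}$ also has degree $\pm1$ over $E_l$, and sends $\bdy D_l$ outside $E_l$.

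Let $Q\subset E_l$ be a small cube. Then $u_m(\bdy D_l)$ misses $W_Q$. By excision, $u_m|_{D_l}$ defines a $q$-chain in $W_Q$ whose boundary is a multiple of $\bdy Q$. Applying $\pi$ shows that the multiple is $\pm1$. By \eqref{E:mod4}, the degree of $u_m|_{D_l}$ over the marked cube of $W_Q$ has absolute value at least 2. That cube has the same volume as $Q$. Sum over $Q$ and $l$. As $m\to\infty$, the small cubes exhaust each $E_l$, so $\liminf A(u_m)\ge2(A(v)-\epsilon)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{T:example}]
For each integer $L\ge1$, take the space given by lemma~\ref{L:lower}, and rescale it so that its smallest copies of $W$ have scale 1. Attach it to a ray at the point $L$, by a vertex of $\Sigma$. The resulting proper space $R$ retracts onto each of these spaces by a 1-Lipschitz map. So $R$ is not Lipschitz $k$-connected. Now form $X$ by attaching the dilated space $tR$ to a second ray at the point $t$, for $t=1,2,\dots$.

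Every copy of $W$ in $X$ has an integer scale $s$. Order the vertices of $W$ compatibly with the coordinate orders on its two cubes, and use the $s$-fold edgewise subdivision \cite{EG} on each copy. On $\Sigma$ and $P$ this is the Freudenthal triangulation of the unit grid, so the subdivisions match. Thus $X$ is triangulated with bounded degree and finitely many shapes of simplices. Making the simplices regular changes the metric by a bounded factor.

Cycles and loops split at the attaching points. By lemma~\ref{L:upper}, the Deformation Theorem and the Hurewicz theorem, $X$ is $k$-connected and satisfies condition (b) of theorem~\ref{T:type} with $n=k$. It has $R$ as a Lipschitz retract, so it is not Lipschitz $k$-connected. Finally, take the cone with scaling factors $\lambda_t=t$, based at the attaching points. The retractions $X\to tR$ converge to a Lipschitz retraction of this cone onto a bi-Lipschitz copy of $R$.
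\end{proof}

\section{Further questions}

The complexes of theorem~\ref{T:example} have no cocompact group action. We have not decided whether, for $n\ge2$, a group satisfying the hypothesis of corollary~\ref{C:groups} must have Lipschitz $n$-connected cones. The example suggests looking for a group in which multiples of cycles are unusually cheap to fill at many scales. We also do not know the best modulus of continuity for fillings of Lipschitz spheres in theorem~\ref{T:cones}. Our results show only that it can be taken to be $t^\alpha$ for any $\alpha<1$, and that it cannot in general be uniformly linear.

\end{document}
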